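\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cA}{\mathcal A}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bA}{\mathbb A}
\newcommand{\fm}{\mathfrak m}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}\newcommand{\fd}{\mathfrak d}\newcommand{\fJ}{\mathfrak J}
\newcommand{\fr}{\mathfrak r}\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\loc}{\mathrm{loc}}\newcommand{\St}{\mathrm{St}}
\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\CNL}{\mathrm{CNL}_{\mathcal O}}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}
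\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\EP}{EP}\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Gal}{Gal}
\theoremstyle{definition}
\newtheorem{thm}[subsubsection]{Theorem}\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{pp}[subsubsection]{Proposition}\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{defn}[subsubsection]{Definition}

\title[Residually abelian Galois representations]{On the automorphy of residually abelian Galois representations of rank $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the automorphy of strongly irreducible, regular, polarized $p$-adic Galois representations of any rank, over totally real or CM fields, which are residually sums of characters and are ordinary or potentially diagonalizable at each $p$-adic place. The prime and the characters are arbitrary, and residual automorphy is not assumed.
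\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
An automorphy lifting theorem needs an automorphic form to start from. For a residually reducible representation of rank 2, Eisenstein series supply one, so a lifting theorem gives a case of the Fontaine--Mazur conjecture outright. Skinner and Wiles \cite{SW} proved such a theorem when the residual characters cut out an abelian extension of $\bQ$. Dotto and Thorne \cite{DT} have recently treated all totally real fields $F$. They prove that an irreducible, ordinary, almost everywhere unramified $\rho:G_F\to\GL_2(\Qp)$ with reduction $\overline\chi_1\oplus\overline\chi_2$ is modular, provided that $p$ is odd, $\det\rho=\epsilon^{-1}$, and $\overline\chi_1\ne\overline\chi_2$ on $G_{F(\zeta_p)}$.

In higher rank there are two obstacles. The lifting theorems of \cite{Tho15,ANT} require a Steinberg place, distinct residual constituents, and further conditions on the residual image. Moreover, the evident automorphic lifts of a sum of characters are not cuspidal. This paper deals with both.

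\subsection{Results of this paper}
The terminology is recalled in \S\ref{notation}.

\begin{thm}\label{main}
Let $F$ be a totally real or CM field, let $p$ be any prime, and let $n\ge1$. Let $\rho:G_F\to\GL_n(\Qp)$ be continuous and almost everywhere unramified, and suppose that:
\begin{enumerate}
\item $\rho$ is polarized and strongly irreducible.
\item For each $v\mid p$, $\rho|_{G_{F_v}}$ is regular, and is either ordinary or potentially diagonalizable.
\item $\overline\rho^{\mathrm{ss}}$ is a sum of characters.
\end{enumerate}
Then $\rho\cong r_{\pi,\iota}$ for a cuspidal, regular algebraic, polarizable automorphic representation $\pi$ of $\GL_n(\bA_F)$.
\end{thm}

The characters may all be equal, $p$ may divide $2n$, and $F$ may contain $\zeta_p$. In rank 2, the three conditions of \cite{DT} listed above disappear, non-ordinary places are allowed, and oddness becomes a conclusion.

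\begin{cor}\label{rank2}
Let $F$ be totally real, let $p$ be any prime, and let $\rho:G_F\to\GL_2(\Qp)$ be continuous, irreducible, almost everywhere unramified and residually reducible. If $\rho$ satisfies condition (2) above, then it is modular.
\end{cor}
\begin{proof}
If $\rho$ is not strongly irreducible, then by regularity it is induced from an algebraic character of a quadratic CM extension, and is modular. Otherwise Thm.~\ref{main} applies to $\ad^0\rho$. By \cite{Tay12}, complex conjugations have trace $\pm1$ on an irreducible, regular, essentially self-dual automorphic Galois representation of odd rank. So none of them is scalar in $\rho$. Thus $\rho$ is totally odd, hence polarized, and Thm.~\ref{main} applies to $\rho$.
\end{proof}

Tensor products preserve polarizations, potential diagonalizability and condition (3), so we also get cases of functoriality.

\begin{cor}
Let $\pi,\pi'$ be cuspidal, regular algebraic and polarizable, of any ranks. Suppose that their $p$-adic Galois representations are potentially diagonalizable above $p$ and residually sums of characters. If $r_{\pi,\iota}\otimes r_{\pi',\iota}$ is regular and strongly irreducible, then it is automorphic.
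\end{cor}

One expects Thm.~\ref{main} to hold with ``irreducible'' in (1) and ``regular'' alone in (2). We do not prove either strengthening.

\subsection{Methods}
\subsubsection{Lifting}
Let $\rho_0$ be automorphic and congruent to $\rho_1$. We join the \emph{images} of these representations by a group of matrices over a ring $A$. This group has enough Taylor--Wiles elements away from a divisor $u=0$. After a soluble base change it is realized modulo $u^N$ by a Galois representation. Taylor--Wiles places kill the dual Selmer group up to $u^C$, with $C$ independent of $N$. Hensel's lemma then turns the approximate family into an exact one, along which the support of the patched module propagates.

In the ordinary case the family passes through a point of characteristic $p$ at which all local representations are trivial, and we apply Taylor's Ihara avoidance there. This also produces automorphic lifts with prescribed monodromy. With those lifts, a second family and Harris's tensor product trick give the potentially diagonalizable case.

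\subsubsection{Residual automorphy}
We add one character at a time, raising the level to Steinberg at an inert place $v$. In the Weil representation of $U(1)\times U(n)$ at $v$, consider the components attached to the trivial character and to a non-trivial character of $p$-power order. Modulo $p$ they agree up to trivial constituents. Their Euler--Poincar\'e pairings with tempered representations have opposite signs, and this forces the Steinberg representation to occur. Ihara's lemma is not needed.

\subsection{Related works}
The closest lifting argument is that of Thorne \cite{Tho26}, who uses Hensel's lemma and uniform Selmer bounds to prove modularity in rank 2 from a sufficiently deep congruence. Section \ref{ALT} develops that idea in families. Patching at points of characteristic $p$ comes from \cite{SW,Tho15,Pan,DT}, and ultrapatching from \cite{Sch}. Taylor--Wiles places that are not residually regular are used in \cite{Pan,NT23}. We also borrow Ihara avoidance from \cite{Tay08}, the tensor product trick from \cite{BLGGT}, and the deduction of oddness from \cite{Cal}. Congruences of types at inert places were used to raise the level in \cite[\S4]{NT21}.

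In rank 2, the authors of \cite{DT} announce an argument removing their condition on $\overline\chi_1/\overline\chi_2$. Non-ordinary residually reducible cases over $\bQ$, or over abelian fields in which $p$ splits, are treated in \cite{Pan,Die}. The case $F=\bQ$, $p=2$ is treated in \cite{Tho26,OAI}.

\subsection{Structure of this paper}
Section \ref{prelim} contains algebraic preliminaries. The lifting theorems are proved in Section \ref{ALT}, and residual automorphy, independently, in Section \ref{LR}. Section \ref{deduction} combines them.

\subsection{Notation}\label{notation}
Fix $\iota:\Qp\cong\mathbb C$. The coefficient field $E$, enlarged when convenient, has integers $\cO$, uniformizer $\varpi$ and residue field $k$. The category $\CNL$ consists of complete Noetherian local $\cO$-algebras with residue field $k$. The cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. For a matrix $g$, $\disc g$ is the discriminant of its characteristic polynomial.

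A representation is \emph{strongly irreducible} if it is irreducible on every open subgroup. Let $F^+$ be the maximal totally real subfield of $F$, and $c\in G_{F^+}$ a complex conjugation. We call $\rho$ \emph{polarized} if there are a character $\mu$ of $G_{F^+}$, constant on complex conjugations, and a non-degenerate symmetric pairing with
\[\langle\rho(g)x,\rho(cgc)y\rangle=\mu(g)\langle x,y\rangle\qquad(g\in G_F).\]
This is the totally odd case of \cite[\S2.1]{BLGGT}.

At $v\mid p$, \emph{regular} means de Rham with distinct Hodge--Tate weights at each embedding. The \emph{gaps} are the differences of consecutive weights. \emph{Ordinary} means upper triangular, with de Rham diagonal characters whose weights increase strictly at each embedding. Two crystalline representations \emph{connect} if they lie on a common component of a crystalline lifting ring. \emph{Potentially diagonalizable} means connecting to a sum of characters over a finite extension \cite[\S1.4]{BLGGT}.

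A \emph{soluble extension} is a tower of cyclic extensions of totally real or CM fields. There are such extensions with arbitrarily large completions at finitely many finite places, linearly disjoint from a given finite extension \cite[Lem.~4.1.2]{CHT}. Compact $p$-adic analytic groups have open Frattini subgroups, so we can also keep the image of a given $p$-adic representation unchanged. Automorphy of a polarized representation that stays irreducible ascends and descends along soluble extensions \cite[Lem.~2.2.2]{BLGGT}.

An imaginary CM field $F$ is \emph{standard} if $\zeta_{2p}\in F$ and $F/F^+$ is split above $p$ and unramified at all finite places. Over such a field a \emph{polarized homomorphism} is a homomorphism $r:G_{F^+}\to\cG_n(A)$ as in \cite[\S2.1]{CHT}, of multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$. It amounts to a representation $\rho$ of $G_F$ and an invertible symmetric matrix $\Xi$ with $\rho(cgc)=\epsilon^{1-n}(g)\,\Xi\,{}^t\rho(g)^{-1}\Xi^{-1}$.

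RACSDC means regular algebraic, conjugate self-dual and cuspidal. Such a $\pi$ is tempered, and $r_{\pi,\iota}$ satisfies local-global compatibility at all places \cite{Car}. Its conjugate self-dual irreducible factors carry symmetric pairings \cite{BC}. It is ordinary at $v$ exactly when $\pi$ is $\iota$-ordinary at $v$ \cite[\S2]{Tho15}. We write $G$ for the unitary group of $\sum x_ix_i^c$ over a standard field, which is definite and quasi-split at all finite places. For base change and descent between $G$ and $\GL_n$ we use \cite{Lab}.

Section \ref{LR} uses the endoscopic classification of generic parameters for unitary groups \cite{Mok,KMSW}. Its formerly outstanding inputs are supplied by the preprints \cite{AGIKMS,HD}.

\section{Commutative algebra and local lifting rings}\label{prelim}

\subsection{Hensel's lemma}
\begin{lemma}\label{hensel}
Let $R_*\to A$ be a surjection in $\CNL$, let $u\in\fm_A$, let $J\subset\fm_A$ be an ideal, and let $N>2C$. Let $\varphi:R\to A/u^NJ$ be a map of $R_*$-algebras in $\CNL$. Suppose that $g$ elements of $\Omega=\widehat\Omega_{R/R_*}\otimes_\varphi A/u^N$ span a submodule containing $u^C\Omega$.

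Then there are an $R_*\ps{X_1,\dots,X_g}$-algebra $R'\in\CNL$ and $R_*$-algebra maps $R'\twoheadrightarrow R$ and $\widetilde\varphi:R'\to A$ such that:
\begin{enumerate}
\item $\widetilde\varphi\equiv\varphi\bmod u^{N-C}J$.
\item $R_*\ps X\to R'$ is an isomorphism on completed local rings at each point in the image of $\Spec A[1/u]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Present $R$ as a quotient of $R_*\ps{X,Y_1,\dots,Y_m}$, with all variables killed by $\varphi$ and the $dX_i$ equal to the given elements. By hypothesis, and since $R_*\to A$ is onto, there are relations $f_1,\dots,f_m$ whose images over $A$ satisfy $f(0)\in u^NJ$ and $\partial f/\partial Y(0)\equiv u^C\cdot1\bmod u^N$. Put $R'=R_*\ps{X,Y}/(f)$.

On substituting $X=0$ and $Y=u^{N-C}y$, the system $f$ becomes $u^N$ times
\[a+My+u^{N-2C}(\text{terms of degree}\ge2),\]
with $a$ a vector over $J$ and $M$ invertible. Successive approximation gives a zero $y$ with entries in $J$, and so defines $\widetilde\varphi$. At this zero $\partial f/\partial Y$ is $u^C$ times an invertible matrix. Lift the zero to $R_*$ and translate it to the origin. The formal implicit function theorem then gives (2).
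\end{proof}

\subsection{Patching modules of unbounded rank}
Fix a non-principal ultrafilter on the positive integers. The words ``most'' and ``limit'' refer to it. Rings in $\CNL$ are compact, so sequences in them have limits. The limit of ideals $I_j$ is the ideal of limits of sequences $f_j\in I_j$.

Let $S_\infty$ be a power series ring over $\cO$ and let $\cP=S_\infty\ps{w_1,\dots,w_b}$. Let $M_j$ be $\cP$-modules, finite over $S_\infty$. Suppose that for each $l$, the module $M_j/\fm_{S_\infty}^l$ is free over $S_\infty/\fm_{S_\infty}^l$ for large $j$. Put $\fJ=\lim\Ann_\cP M_j$.

\begin{lemma}\label{patch}
There is a $\cP$-module $M_\infty$, killed by $\fJ$, with the following properties.
\begin{enumerate}
\item $M_\infty/\varpi$ depends only on the modules $M_j/\varpi$.
\item Let $\cP/\fp=\cO$. If every $M_j/\fp$ surjects onto $\cO$, then $M_\infty\otimes k(\fp)\neq0$. If most $M_j/\fp$ are killed by a fixed power of $\varpi$, then $M_\infty\otimes k(\fp)=0$.
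\item Let $\Sigma$ be the union of those irreducible components of $V(\fJ)$ that have dimension $\dim S_\infty$ and whose generic point lies in the support of $M_\infty$. Let $\fp$ be a prime such that all components of $V(\fJ)$ through $\fp$ have dimension at most $\dim S_\infty$. Then $\fp\in\Sigma$ if and only if $M_\infty\otimes k(\fp)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\overline w_i$ be the endomorphism of $M_j$ given by $w_i$. The Koszul complex $K_j$ of the operators $w_i-\overline w_i$ on $M_j\ps w$ resolves $M_j$ and lies in degrees $[0,b]$. For large $j$ its terms are free modulo $\fm_\cP^l$. Let $K$ be the inverse limit over $l$ of the ultraproducts of the $K_j/\fm_\cP^l$. Its terms are completions of free $\cP$-modules, hence flat. Put $M_\infty=H_0(K)$.

Elements of $\Ann M_j$ are null-homotopic on $K_j$, and linear maps pass to the limit. So elements of $\fJ$ are null-homotopic on $K$. Property (1) holds by construction. For (2), pass to the limit either the surjections to $\cO$, or linear maps expressing a power of $\varpi$ on $K_{j,0}/\fm_\cP^l$ through the differential and generators of $\fp$.

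For (3) we may assume $\fJ\subset\fp$. Choose $f_1,\dots,f_b\in\fJ$ forming a regular sequence in $\cP_\fp$. The tensor product of $K_\fp$ with their Koszul complex is quasi-isomorphic to $(K/fK)_\fp$, which lies in degrees at most $b$. If $i$ is the top degree in which $K_\fp$ has homology, then $H_{i+b}$ of this tensor product is $H_i(K_\fp)$. Hence $i=0$, and
\[M_{\infty,\fp}\cong H_b(K/fK)_\fp\subset(K_b/fK_b)_\fp.\]
The last module embeds in a product of copies of $\cP_\fp/(f)$. So $M_{\infty,\fp}$ is $\fp$-adically separated and its associated primes have height $b$. The first fact shows that $M_\infty\otimes k(\fp)\neq0$ if and only if $M_{\infty,\fp}\ne0$. The second shows that this holds if and only if $\fp\in\Sigma$.
\end{proof}

\subsection{Local lifting rings}\label{local}
Let $F_v$ be a completion of a standard field at a finite place, with Galois group $G_v$. Let $R_v^\square$ be the lifting ring of the trivial representation $G_v\to\GL_n(k)$. The next two lemmas are variants of \cite[Lem.~3.1]{Tay08} and \cite[\S6.2]{ACC}. We give proofs because $p$ is arbitrary.

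Suppose that $v\nmid p$ and $q_v\equiv1\bmod p^n$. Let $\chi=(\chi_1,\dots,\chi_n)$ be distinct characters of $k(v)^\times$ of order dividing $p^n$. Let $R_v^\chi$ be the quotient of $R_v^\square$ over which inertia has characteristic polynomial $\prod(X-\chi_i)$. Define $R_v^1$ likewise, using $(X-1)^n$. Then $R_v^\chi/\varpi=R_v^1/\varpi$.

These rings are completions at $(1,1)$ of schemes of pairs $(\mathsf f,\mathsf s)$ with $\mathsf f\mathsf s\mathsf f^{-1}=\mathsf s^{q_v}$. The scheme for $R_v^1$ is stratified by the Jordan type $\mathbf n$ of $\mathsf s$. Each stratum is irreducible and smooth over $\cO$ of relative dimension $n^2$. We call its closure $X_{\mathbf n}$; it contains $(1,1)$ in its special fibre.

\begin{lemma}\label{tame}
Both rings are equidimensional of dimension $1+n^2$, with generic points of characteristic $0$. Each generic point of $\Spec R_v^1/\varpi$ lies on just one component of $\Spec R_v^1$. The scheme $\Spec R_v^\chi$ is geometrically irreducible.
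\end{lemma}
\begin{proof}
Consider a generic point of the special fibre, of type $\mathbf n$. There $\mathsf f$ has a different eigenvalue on each Jordan block of $\mathsf s$, and is a polynomial in $\mathsf s$ on that block. If the point lies on $X_{\mathbf n'}$, then $\mathbf n'$ dominates $\mathbf n$. The eigenvalues of $\mathsf f$ also fall into $q_v$-strings of lengths $\mathbf n'$, so $\mathbf n'$ refines $\mathbf n$. Thus $\mathbf n'=\mathbf n$. The strata are smooth, so the claims for $R_v^1$ follow on completing.

In type $\chi$ the relation says that $\mathsf f$ and $\mathsf s$ commute. The generic points above lift to characteristic $0$ using companion matrices, and the generic fibre is smooth of dimension $n^2$. To see that $\Spec R_v^\chi[1/p]$ is geometrically connected, scale $\mathsf f-1$ to zero, triangularize $\mathsf s$ integrally, and scale its off-diagonal entries to zero. Integral conjugation preserves components \cite[\S1.2]{BLGGT}.
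\end{proof}

Now let $v\mid p$, with $d=[F_v:\bQ_p]\ge n^2$. Let $\Lambda_v\subset\widetilde\Lambda_v$ be the completed group algebras of the torsion-free parts of the pro-$p$ completions of $(\cO_{F_v}^\times)^n$ and $(F_v^\times)^n$. Let $\psi_1,\dots,\psi_n:G_v\to\widetilde\Lambda_v^\times$ be the universal characters. Let $R_v^{\mathrm{ord}}$ be the quotient of $R_v^\square\widehat\otimes\widetilde\Lambda_v$ by the relations
\begin{equation}\label{ordrel}
\det(X-\rho(g))=\prod_i(X-\psi_i(g)),\qquad(\rho(g_1)-\psi_1(g_1))\cdots(\rho(g_n)-\psi_n(g_n))=0.
\end{equation}
Let $\mathcal Z\subset\Spec\widetilde\Lambda_v$ be the locus where $\psi_i/\psi_j\in\{1,\epsilon\}$ for some $i\ne j$.

\begin{lemma}\label{ord}
$\Spec R_v^{\mathrm{ord}}$ has one component of dimension $e=1+n^2+dn(n+1)/2$, and the others have dimension at most $e-2$. The first is geometrically irreducible and generically of characteristic $0$. It contains every point admitting a stable flag with graded pieces $\psi_1,\dots,\psi_n$. Away from $\mathcal Z$, the underlying reduced scheme is regular.
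\end{lemma}
\begin{proof}
Put $\nu=n(n-1)/2$, and let $\mathcal F$ be the projective scheme of such flags. Its closed fibre is the flag variety, so $\mathcal F$ is connected. The maximal pro-$p$ quotient of $G_v$ has $d+2$ generators and one relation. So the completed local rings of $\mathcal F$ at closed points are defined by $\nu$ equations in $(d+3)\nu$ variables over $\widetilde\Lambda_v$, and their components have dimension at least $e$.

The locus $\mathcal Z$ has codimension at least $d+1$, so its preimage has dimension at most $e+\nu-d-1\le e-2$. The cokernel of the Jacobian is $H^2$ of $G_v$ acting on strictly upper triangular matrices, which vanishes off $\mathcal Z$ by local duality. Thus $\mathcal F$ is a local complete intersection of dimension $e$, and off $\mathcal Z$ it is regular and flat over $\widetilde\Lambda_v$. It is therefore normal, hence irreducible. The same holds after extending $\cO$.

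Off $\mathcal Z$, the relations \eqref{ordrel} provide a unique flag, so $\mathcal F\to\Spec R_v^{\mathrm{ord}}$ is a surjective closed immersion there. Over $\mathcal Z$ each point has a flag for some ordering of the $\psi_i$, so the bound $e-2$ applies.
\end{proof}

Finally, fix an interval of weights and let $R_v^{\mathrm{cr}}$ be the reduced $\cO$-flat crystalline lifting ring with weights in that interval. Its generic fibre is regular, of dimension at most $n^2+dn(n-1)/2$, with equality at points of regular weight \cite{Kis}. A lattice whose finite quotients are subquotients of crystalline lattices with weights in the interval is itself such a lattice \cite{Liu}.

\section{Automorphy lifting theorems}\label{ALT}

\subsection{Statement of main results}
Let $F$ be standard and $n\ge2$. Let $r_0,r_1:G_{F^+}\to\cG_n(\cO)$ be polarized homomorphisms, unramified almost everywhere, with the same reduction $\overline r$. Assume that $\overline r$ has soluble image, that the underlying representations $\rho_0,\rho_1$ are regular, and that $\rho_0$ comes from a RACSDC representation.

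\begin{thm}\label{ordlift}
If $\rho_0$ and $\rho_1$ are strongly irreducible and ordinary at all $v\mid p$, then $\rho_1$ is automorphic.
\end{thm}

\begin{thm}\label{types}
Suppose that $\rho_0$ is strongly irreducible and ordinary at all $v\mid p$. For $v\nmid p$ let $\mathbf n_v=\mathbf n_{v^c}$ be Jordan types, almost all trivial, and let $K\geq 2$. Over some soluble extension there is a RACSDC $\pi$ such that:
\begin{enumerate}
\item $r_{\pi,\iota}$ is strongly irreducible, and has the same semisimplified reduction as $\rho_0$.
\item It is ordinary above $p$, with all gaps at least $K$.
\item Its monodromy operator has type $\mathbf n_v$ at each place above $v\nmid p$.
\end{enumerate}
\end{thm}

\begin{thm}\label{minlift}
The representation $\rho_1$ is automorphic if the following conditions hold.
\begin{enumerate}
\item There is an open subgroup $H'\subset G_{F(\zeta_{p^\infty})}$ on which both $\rho_i$ are absolutely irreducible, and in which the elements with $\disc\rho_0(g)\disc\rho_1(g)\neq0$ are dense.
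\item At each $v\nmid p$, the two monodromy operators have the same type.
\item At each $v\mid p$, either the $\rho_i$ connect over a finite extension, or both are ordinary and all gaps of $\rho_0$ are at least $2$.
\end{enumerate}
\end{thm}

Condition (1) of Thm.~\ref{minlift} holds when both $\rho_i$ are strongly irreducible. Indeed, the identity component of each algebraic monodromy group is then reductive with scalar centre, and has distinct weights by Sen theory. Its derived group lies in the Zariski closure of every open subgroup of $G_{F(\zeta_{p^\infty})}$. Take $H'$ on which both closures are connected.

We prove the three theorems together. The first two form the \emph{ordinary case}, and in the second we take $r_1=r_0$. Put $\cO'=\cO\times_k\cO$ and $r=(r_0,r_1):G_{F^+}\to\cG_n(\cO')$.

After a soluble extension preserving the image of $r$, there is a finite set $S=S_o\sqcup S_c\sqcup T$ of places of $F^+$, split in $F$, as follows. We identify each with a chosen place of $F$ above it.
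\begin{itemize}
\item $r$ is unramified outside $S$, and $\overline r$ is trivial on $G_v$ for $v\in S$.
\item $S_o\sqcup S_c$ is the set of $p$-adic places, all of degree at least $n^2$. In the ordinary case $S_c=\varnothing$.
\item At $S_c$ the $\rho_i$ connect. At $S_o$ they are ordinary, with diagonal characters valued in $1+2p\cO$.
\item At $T$ inertia acts unipotently and $q_v\equiv1\bmod p^n$. In Thm.~\ref{types}, $T$ contains the places with $\mathbf n_v$ non-trivial.
\end{itemize}
Let $\Lambda\subset\widetilde\Lambda$ be the completed tensor products over $S_o$, and put $R^\square_\loc=\widetilde\Lambda\,\widehat\otimes\,\widehat\bigotimes_{v\in S}R_v^\square$. For $?\in\{1,\chi\}$, let $R_\loc^?$ be its quotient defined by $R_v^{\mathrm{ord}}$, $R_v^{\mathrm{cr}}$ and $R_v^?$ at $S_o$, $S_c$ and $T$ respectively.

\subsection{Families of matrix groups}
Let $B\in\CNL$ be given with an isomorphism $B/J\cong\cO'$, and so with two points $x_0,x_1:B\to\cO$. Let $\Phi\subset\cG_n(B)$ be the group of elements that have multiplier in $\cO^\times$ and reduce modulo $J$ into $r(G_{F^+})$. Put $\Phi^\circ=\Phi\cap\GL_n(B)$. As $\epsilon(G_F)$ is torsion-free, this is the preimage of $r(G_{F(\zeta_{p^\infty})})$.

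\begin{defn}\label{family}
A \emph{family} consists of such a ring $B$, an element $u\in\fm_B$, and maps $R_\loc^1\to B\to A$ in $\CNL$. We require that $x_i$ induce the local data of $\rho_i$, that $x_i$ extend to $A$, that $x_i(u)\ne0$, and that $uA$ contain a power of $\fm_B$. Say that a set of matrices \emph{nearly spans} if its $A$-span contains $uM_n(A)$. We further require:
\begin{enumerate}
\item There are finite nearly spanning sets $\fh,\fh'\subset\Phi^\circ$ and an open subgroup $\Phi_1\subset\Phi^\circ$, normal in $\Phi$, such that $\disc g$ divides $u$ in $A$ for all $g\in(\fh\cup\fh'\cup\fh'\fh)\Phi_1$.
\item Either $p\mid u$, or $\Phi_1$ nearly spans.
\item For each real place $v$, $r(c_v)$ lifts to an involution $\widetilde c_v\in\Phi$ such that $2$ and the diagonal entries of its symmetric matrix generate an ideal of $A$ containing a power of $u$.
\end{enumerate}
We write $\cW$ for the set of $\Phi$-conjugates of the elements $g$ in (1).
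\end{defn}

\begin{pp}\label{family2}
In the situation of Thm.~\ref{minlift}, there is a family with $A$ a domain and $p\mid u$.
\end{pp}
\begin{proof}
At each $p$-adic place choose a geometrically integral component containing both points, using Lem.~\ref{ord} at $S_o$. Let $B$ be their completed tensor product with a variable $t$ adjoined. It is a domain \cite[Lem.~3.3]{BLGHT}. Set $x_0(t)=0$ and $x_1(t)=\varpi$.

Let $v\in T$. On an open subgroup of $G_v$, $\rho_i$ is given by exponentials of a logarithm $\mathsf X_i$ of Frobenius and of the monodromy operator $\mathsf N_i$, with $[\mathsf X_i,\mathsf N_i]=-\log(q_v)\mathsf N_i$. Write $\mathsf N_1=g\mathsf N_0g^{-1}$ with $g\in\mathrm{SL}_n(E)$. Choose $g(\tau)\in\mathrm{SL}_n(E[\tau])$ with $g(0)=1$ and $g(1)=g$. Conjugate the pair
\[\big((1-\tau)\mathsf X_0+\tau g^{-1}\mathsf X_1g,\ \mathsf N_0\big)\]
by $g(\tau)$, and put $\tau=t/\varpi$. On a smaller open subgroup the exponentials give a lifting over $\cO\ps t$ joining $\rho_0$ to $\rho_1$. After a soluble extension preserving the image of $r$, and restriction of all these local liftings, we have $R_\loc^1\to B$.

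By hypothesis (1) we can choose $\fh,\fh'$ spanning $M_n(E)$ at both $x_i$, with the elements of $\fh\cup\fh'\cup\fh'\fh$ having non-zero discriminants there. By prime avoidance, choose $u$ non-zero at both points, divisible by $p$ and by these discriminants, and with $uM_n(B)$ contained in both spans.

Let $y_1,\dots,y_m$ generate $\fm_B^l$ and put $A_l=B\ps{s_1,\dots,s_m}/(us_i-y_i)$. The rigid generic fibre of $B$ is irreducible \cite[\S2.3]{Con}, so the complement of $u=0$ in its normalization is connected. This complement is the increasing admissible union over $l$ of the regions $|y_i|<|u|$. For large $l$, therefore, $x_0$ and $x_1$ lie on one irreducible component $\Spec A$ of $\Spec A_l$. Since $\fm_B^lA\subset u\fm_A$, we may take $\Phi_1$ to be the kernel of reduction modulo $\fm_B^l$. Condition (3) holds because $2\mid u$.
\end{proof}

\begin{pp}\label{family1}
In the ordinary case there is a family with the following properties.
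\begin{enumerate}
\item $R^1_\loc\to B$ factors through a subring $\cO'\subset B$.
\item $\Spec A$ is the union of integral subschemes $Z_0\ni x_0$ and $Z_1\ni x_1$, lying over the two components of $\Spec\cO'$. Both contain a point $z:A\twoheadrightarrow k\ps t$ with $z(u)\ne0$.
\item The $n!$-th powers of the elements of $\Phi_1$ nearly span.
\end{enumerate}
\end{pp}
\begin{proof}
Take $B=\cO'\ps t$ and $J=(t)$, with constant local liftings. Let $z:B\to k\ps t$ be reduction. As $\Phi^\circ\supset1+tM_n(B)$, each of its open subgroups is Zariski dense in $\GL_n$ at $z$. So we can choose $\fh,\fh'$ as in the previous proof, at the three points $x_0,x_1,z$ simultaneously.

Taking a norm from $B$ to $\cO\ps t$, we find a non-unit $u_1\in\cO\ps t$, non-zero modulo $t$ and modulo $\varpi$, which is divisible by the finitely many discriminants and multiplies $M_n(B)$ into both spans. Choose $l>\operatorname{ord}_\varpi u_1(0)$. Let $\Phi_1$ be the kernel of reduction modulo the open ideal $(\varpi^l,tu_1)$. The $n!$-th powers in $\Phi_1$ span at all three points. So their span contains $u_2M_n(B)$ for some $u_2\in\cO\ps t$ that is non-zero modulo $t$ and modulo $\varpi$. Put $u=u_1^au_2$, with $a$ so large that $\operatorname{ord}_\varpi u(0)<al$. Define
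\[A^\flat=\cO\ps{t,s}/(us-\varpi^{al}),\qquad A=A^\flat\otimes_\cO\cO'.\]
The three points extend to $A$, with $z(s)=0$, and $uA$ contains a power of $\fm_B$.

The ring $A^\flat$ is a domain. Otherwise $us-\varpi^{al}$ would have a factor congruent modulo $\varpi$ to a unit times a positive power of $t$. At $s=0$ this factor would divide $\varpi^{al}$ in $\cO\ps t$, which is impossible.

For $h\in\fh\cup\fh'\cup\fh'\fh$ and $g\in h\Phi_1$, write $\disc g=\alpha-\varpi^l\beta$ with $\alpha$ a unit multiple of $\disc h$. This divides $\alpha^a-us\beta^a$, which is a unit multiple of $\alpha^a$ and so divides $u$. Finally, obtain $\widetilde c_v$ by adding $t$ to the first diagonal entry of the symmetric matrix of $r(c_v)$. That entry and $2$ generate an open ideal of $B$.
\end{proof}

\subsection{Construction of approximate lifts}
\begin{lemma}\label{embed}
Let $\Gamma\to\overline\Gamma$ be a surjection of compact $p$-adic analytic groups whose kernel is a finite $p$-group. Let $\overline f:G_{F^+}\to\overline\Gamma$ be a continuous surjection. For each real place $v$, let $\widetilde c_v$ be a lift of $\overline f(c_v)$ of square $1$. Then, over a totally real soluble extension, $\overline f$ lifts to a surjection onto $\Gamma$ sending complex conjugations above $v$ to conjugates of $\widetilde c_v$.
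\end{lemma}
\begin{proof}
By induction we may assume that the kernel $W$ is abelian and killed by $p$. Let $W^*$ be its Cartier dual. All extensions below are chosen to preserve the images of $\overline f$ and of the action on $W^*$.

The obstruction in $H^2(F^+,W)$ vanishes at the real places and at almost all others. After an extension it is locally trivial everywhere. By Poitou--Tate duality it is then a linear form on the locally trivial classes in $H^1(W^*)$, and restriction is dual to corestriction. Pass to a cyclic extension of degree $p$. Locally trivial classes are inflated from the splitting field of $W^*$, so they are restrictions from the base, and corestriction kills them. Hence a lift exists.

We can modify the lift by a class in $H^1(W)$ with prescribed restrictions at finitely many places whose decomposition groups in the splitting field of $W^*$ are cyclic. Indeed, a class in $H^1(W^*)$ that vanishes at all other places vanishes at these too, by Chebotarev, and the assertion follows by duality. Use the real places to adjust the complex conjugations. For surjectivity, take a finite quotient of $\Gamma$ into which $W$ injects and whose kernel lies in the Frattini subgroup. Use places split in this quotient and in $\zeta_p$, and make their Frobenius elements generate $W$.
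\end{proof}

Fix a family as in Prop.~\ref{family2} or \ref{family1}. From now on $C$ denotes an integer depending only on the family, which may increase from line to line. Let $N$ be large. By Artin--Rees, choose $N'$ such that $\fm_B^{N'}$ maps into $u^NA$ and $J\cap\fm_B^{N'}$ maps into $u^NJA$. Put $\overline B=B/\fm_B^{N'}$ and $\overline A=A/u^N$.

For an extension $L/F$, write $H=G_{L(\zeta_{p^\infty})}$ and $H^+=H\cup Hc$. The group $H^+$ is the kernel of $\epsilon\delta_{L/L^+}$, and $G_{L^+}/H^+$ is procyclic.

\begin{pp}\label{approx}
There are a soluble extension $L/F$ and a polarized homomorphism $\widetilde r:G_{L^+}\to\cG_n(B/(J\cap\fm_B^{N'}))$ lifting $r$, with the following properties.
\begin{enumerate}
\item $\widetilde r$ is unramified outside $S$, and above $S$ it agrees with the local liftings of the family. Complex conjugations map to conjugates of the $\widetilde c_v$.
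\item Over $\overline B$, the image of $H$ contains that of $\cW$. Let $\cW_H\subset H$ be the preimage of the latter. Then $\cW_H$ and the complex conjugations generate $H^+$.
\item Let $p^{m_0}$ be the largest $p$-power order of an element of $\GL_n(L)$. Then $q_v\equiv1\bmod p^{n+m_0}$ at the places above $T$.
\end{enumerate}
In (1), local liftings are transported to conjugate decomposition groups using elements of $\Phi$.
\end{pp}
\begin{proof}
Apply Lem.~\ref{embed} to the image of $\Phi$ modulo $J\cap\fm_B^{N'}$. The multiplier shows that $H$ then surjects onto the image of $\Phi^\circ$. The image of $\Phi$ over $\overline B$ is finite and soluble. Its normal subgroup generated by $\cW$ and the complex conjugations cuts out a totally real extension, over which (2) holds.

Make a further extension, preserving the joint image of $\widetilde r\bmod\fm_B^{N'}$ and $\epsilon$, with large completions at $S$ and at the other ramified places. This preserves (2) and $m_0$, and gives (3). It also makes $\widetilde r$ and the local liftings trivial modulo $\fm_B^{N'}$ on the decomposition groups concerned. They already agree modulo $J$, so (1) holds.
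\end{proof}

We now use $S,T,\Lambda,R_\loc^?$ and so on for the corresponding objects over $L$. By \S\ref{local},
\begin{equation}\label{locdim}
\dim R^?_\loc=\dim\Lambda+n^2|S|+\ell_0,\qquad\text{where }\ell_0=[L^+:\bQ]\,n(n-1)/2.
\end{equation}

\subsection{Taylor--Wiles places}
Let $\ad=M_n(\overline B)$, with the adjoint action of $\widetilde r$. All cocycles of $G_{L^+,S}$ in $\ad(1)\otimes W$, for all discrete $\overline B$-modules $W$, factor through one finite quotient. We take it large enough that $\widetilde r\bmod\fm_B^{N'}$ factors through it too. Choose $g_1,\dots,g_q\in\cW_H$ exhausting the image of $\cW_H$ in this quotient.

For $j\ge1$ choose a set $Q_j$ of $q$ places outside $S$, split in $L(\zeta_{p^{j+m_0}})$, whose Frobenius elements in this quotient are $g_1,\dots,g_q$. Put $Q_0=\varnothing$. Let $R_j$ be the $S$-framed polarized deformation ring of $\overline r$, unramified outside $S\cup Q_j$ and with no local conditions, tensored with $\widetilde\Lambda$. The lift $\widetilde r$ gives $R^\square_\loc$-algebra maps
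\[\varphi:R_j\to R_0\to A/u^NJA.\]
Put $\Omega_j=\widehat\Omega_{R_j/R_\loc^\square}\otimes_\varphi\overline A$.

\begin{pp}\label{TW}
For $j\ge1$ there is an integer $h$, bounded as $j$ varies, such that $h+nq-\ell_0$ elements of $\Omega_j\oplus\overline A^h$ span a submodule containing $u^C(\Omega_j\oplus\overline A^h)$. The constant $C$ does not depend on $N$, $L$ or $j$.
\end{pp}
\begin{proof}
\emph{Step 1: duality.} For a $\overline B$-module $W$ put $X=\ad(1)\otimes W$. Let $\mathsf D(W)$ be the mapping fibre of
\[C^\bullet(G_{L^+,S\cup Q_j},X)\to\bigoplus_{v\in Q_j}C^\bullet(G_v,X)\oplus\bigoplus_{v\mid\infty}C^\bullet(G_v,X)/X^{G_v}.\]
A complex conjugation with symmetric matrix $\Xi$ acts on $X$ by transposition in the coordinate $Y\mapsto Y\Xi$. Its invariants are thus the symmetric matrices, and $\mathsf D$ is exact in $W$, even if $p=2$. By Poitou--Tate, $\mathsf D(W)$ has cohomology only in degrees $1$ and $2$. So it is computed, naturally in $W$, by a complex $d:\mathsf D^1\to\mathsf D^2$ of finite free $\overline B$-modules. The ranks are bounded in $j$, and Tate's Euler characteristic formula gives $\operatorname{rank}\mathsf D^2-\operatorname{rank}\mathsf D^1=-\ell_0$.

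The dual local conditions are a trivialization at $S$ and no condition on $H^1$ at $Q_j$ or $\infty$. They define the relative tangent space of $R_j$. Poitou--Tate duality for Selmer complexes \cite[Ch.~5--6]{Nek} therefore identifies $\operatorname{coker}(d)\otimes\overline A$ with $\Omega_j$.

Now let $W$ be an $\overline A$-module. Let $Z(W)$ consist of the tuples $(\kappa,(m_v)_{v\in Q_j})$, where $\kappa$ is a cocycle in $X$ that is a coboundary at each real place and $\kappa|_{G_v}=\partial m_v$. Then $Z(W)\cong\ker(d\otimes W)\oplus W^{n^2}$ naturally. We will find $n^2+nq$ natural linear maps $Z(W)\to W$ whose common kernel is killed by $u^C$.

\emph{Step 2: the cocycle on a small subgroup.} Write $\rho$ for the representation over $\overline A$. Each $\kappa$ is unramified at $Q_j$, so the choice of $Q_j$ gives
\begin{equation}\label{tracezero}
\tr(\kappa(g)\rho(g)^i)=0\qquad(g\in\cW_H,\ i\ge0).
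\end{equation}
Extend $\cD(g)=\kappa(g)\rho(g)$ linearly to a derivation of $\overline A[H]$. Lift $\fh,\fh'$ to $H$, and let $H_1\subset H$ be the preimage of the image of $\Phi_1$ over $\overline B$. If $x$ lies in the span of $\fh H_1$ and $\rho(x)=0$, then $\tr(\rho(h')\cD(x))=\tr\cD(h'x)=0$ for all $h'\in\fh'$. Hence $u\cD(x)=0$.

Choose $y_a$ in the span of $\fh$ with $\rho(y_a)=uE_{a1}$, and put $m=\sum_a\cD(y_a)E_{1a}$. For $g\in H_1$, apply the last observation to $x=gy_a-\sum_b\rho(g)_{ba}y_b$. Multiplying on the right by $E_{1a}$ and summing over $a$ gives
\[u^2\kappa(g)=u(m-gm)\qquad(g\in H_1).\]

\emph{Step 3: the cocycle on $H^+$.} We define $m_\kappa\in X$, linear in $\kappa$, such that $u^C\kappa|_{H^+}=0$ whenever $m_\kappa$ is scalar.

Suppose first that $p\mid u$. The cocycle $\kappa'=u^2\kappa+\partial(um)$ vanishes on $H_1$, and $e=[H^+:H_1]$ is at most $2[\Phi^\circ:\Phi_1]$. Put $m_\kappa=eum+\sum_{g\in H^+/H_1}\kappa'(g)$. Then $eu^2\kappa=-\partial m_\kappa$ on $H^+$. This suffices, since $e\mid u^C$ and $H^+$ fixes scalars.

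Suppose instead that $\Phi_1$ nearly spans, and put $m_\kappa=m$. If $m$ is scalar, then $u^2\kappa$ vanishes on the normal subgroup $H_1$, so its values are $H_1$-invariant. Hence $u^3\kappa$ is a scalar cocycle $a$, and $a|_{H^+}$ is a homomorphism. Since $\disc\rho(g)=\det(\tr\rho(g)^{i+i'})_{0\le i,i'<n}$, equation \eqref{tracezero} gives $ua=0$ on $\cW_H$. For a complex conjugation $c'$ with matrix $\Xi$ we have $2a(c')=0$. Also $a(c')\Xi$ has zero diagonal, being of the form ${}^tY-Y$. So $u^Ca(c')=0$ by Def.~\ref{family}(3). Now apply Prop.~\ref{approx}(2).

\emph{Step 4: the linear maps.} Let $\gamma$ generate $G_{L^+}/H^+$ topologically. Take the $n^2-1$ coordinates of $m_\kappa$ modulo scalars, the entry $\kappa(\gamma)_{11}$, and the traces $\tr(m_v\rho(\Frob_v)^i)$ for $v\in Q_j$ and $0\le i<n$.

Suppose that all of these vanish. Then $u^C\kappa$ vanishes on $H^+$, so $u^{C}\kappa(\gamma)$ is $H$-invariant. After one more multiplication by $u$ it is scalar, hence zero. Thus $u^C\kappa=0$, and $u^Cm_v$ commutes with $\rho(\Frob_v)$. For the universal matrix $g$, the map $Y\mapsto([g,Y],(\tr Yg^i)_i)$ has a left inverse once $\disc g$ is inverted. As $\disc\rho(\Frob_v)$ divides $u$, we get $u^Cm_v=0$.

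\emph{Step 5: conclusion.} Put $h=\operatorname{rank}\mathsf D^1+n^2$. By Yoneda's lemma our maps extend to linear forms on $\overline A^h$. Together with $d$ they give
\[\alpha:\overline A^h\to(\mathsf D^2\otimes\overline A)\oplus\overline A^{n^2+nq},\]
with $u^C\ker(\alpha\otimes W)=0$ for all $W$. Taking $W=\operatorname{coker}{}^t\alpha$ shows that $\beta\alpha=u^C$ for some $\beta$. The target of $\alpha$ has rank $h+nq-\ell_0$. Map it to $\Omega_j\oplus\overline A^h$ by the natural projection and $\beta$. The image surjects onto $\Omega_j$ and contains $0\oplus u^C\overline A^h$, as required.
\end{proof}

We now fix $N>2C+2n^2$, and with it $L$.

\subsection{Automorphic forms and Hecke algebras}
Let $\Gamma_j$ be the Galois group over $L^+$ of the maximal pro-$p$ extension of the splitting field of $\overline r$ unramified outside $S\cup Q_j$. Choose $\gamma_1,\dots,\gamma_m\in G_L$ which, with $c$, generate $\Gamma_0$. Include among them a Frobenius lift and a tame generator at each place of $T$. Together with tame generators $\sigma_1,\dots,\sigma_q$ at $Q_j$, they generate $\Gamma_j$.

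Let $\Pi$ be the free product of $\langle c\rangle$ and the free group on the symbols $\gamma_i,\sigma_i$. It maps to each $\Gamma_j$ with dense image. Let $\Pi^0$ be its subgroup of index $2$ corresponding to $L$. The polarized homomorphisms of $\Pi$ form a smooth integral $\cO$-scheme $\cX$, the product of $\GL_n^{m+q}$ and the scheme of invertible symmetric matrices.

Let $\cC\subset\cO[\cX]$ be generated by the coefficients of the characteristic polynomials of elements of $\Pi^0$. It is of finite type \cite[\S2]{Che}. Let $\fd\subset\cC$ be generated by the determinants $\det(\tr g_ag'_b)_{1\le a,b\le n^2}$ with $g_a,g_b'\in\Pi^0$. Its non-vanishing locus $U$ is the locus of absolute irreducibility.

\begin{lemma}\label{smooth}
Over $U$, the map $\cX\to\Spec\cC$ is smooth of relative dimension $n^2$, and its geometric fibres are conjugacy classes.
\end{lemma}
\begin{proof}
Over $U$ the Cayley--Hamilton quotient of $\cC[\Pi^0]$ is an Azumaya algebra \cite[Cor.~2.23]{Che}. It has the anti-involution $g\mapsto\epsilon^{1-n}(g)cg^{-1}c$. Consider pairs consisting of an isomorphism with $M_n$ and a matrix $\Xi$ inducing this anti-involution. They form a $\mathbb G_m$-torsor over a $\mathrm{PGL}_n$-torsor over $U$. This scheme is integral, so ${}^t\Xi=\pm\Xi$ on it with a constant sign. The sign is $+$ because $\cX_U$ has points of characteristic $0$. So the scheme is $\cX_U$.
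\end{proof}

Let $P$ be the completion of $\cC$ at the image of $\overline r$, tensored with $\widetilde\Lambda$. Let $\cR$ be the completion of $\cX$ at $\overline r$, tensored with $\widetilde\Lambda$, with $n^2(|S|-1)$ frame variables adjoined. Each $R_j$ is a quotient of $\cR$. The rings $P$ and $\cR$ are equidimensional, $\dim\cR=\dim P+n^2|S|$, and $P\to\cR$ is flat away from $V(\fd)$. Characteristic polynomials over $P$ extend continuously to the profinite completion of $\Pi^0$.

Consider algebraic modular forms on $G$ over $L^+$, with coefficients in a lattice in the algebraic representation given by the weights of $\rho_0$ at $S_c$. The level is hyperspecial except as follows.
\begin{itemize}
\item At $T$ it is Iwahori, with the character $?\in\{1,\chi\}$.
\item At $Q_j$ it is the kernel of the map from the Iwahori subgroup to the quotient $\Delta_j=(\bZ/p^j)^{nq}$ of its torus. We put $\Delta_0=1$.
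\item At $S_o$ it runs through Hida's tower, with the torsion of the diagonal torus acting trivially.
\end{itemize}
Take ordinary parts at $S_o$, and localize at $\overline r$ and $\fm_{\widetilde\Lambda}$. Let $M_j^?$ be the inverse limit of the $\cO$-duals.

The stabilizers in $G(L^+)$ have $p$-exponent dividing $p^{m_0}$. So they are killed by $\chi$ and map trivially to $\Delta_j$. They also map trivially to any given finite quotient of the torsion-free diamond group at $S_o$, once the $\Gamma_0$-level is deep enough. The usual arguments of Hida theory \cite[\S2]{Ger} therefore give the following.
\begin{itemize}
\item $M_j^?$ is finite free over $\Lambda[\Delta_j]$. Its $\Delta_j$-coinvariants form the module of Iwahori level at $Q_j$, which surjects onto $M_0^?$.
\item Its fibres at classical weights are dual to spaces of classical ordinary forms.
\item If $S_c=\varnothing$, then $M_j^1/\varpi=M_j^\chi/\varpi$, compatibly with the Hecke operators.
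\end{itemize}

The semisimple Galois representation of each classical eigenform is multiplicity free, by regularity. It carries a symmetric pairing by \cite{BC}, so it gives a point of $\cX$. By Chebotarev and the density of classical weights, $P$ acts on $M_j^?$ through Hecke operators, and semisimply on classical fibres. These Galois representations satisfy the local conditions defining $R_\loc^?$.

Let $S_\infty=\Lambda\ps{Y_{i,a}}$, with $1\le i\le q$ and $1\le a\le n$. Map it to $P$ by the coefficients of the characteristic polynomials of the $\sigma_i-1$. By local-global compatibility the $Y_{i,a}$ act, up to sign, as elementary symmetric functions in the standard generators of the augmentation ideal $\mathfrak a$ of $\cO[\Delta_j]$. A power series ring is finite free over its symmetric subring. So Lem.~\ref{patch} applies, once we choose a surjection $\cP=S_\infty\ps w\to P$. We obtain $M_\infty^?$, $\fJ^?$ and $\Sigma^?\subset\Spec P$.

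\subsection{The patching argument}
Let $R_\infty$ be the quotient of $\cR$ by the limit of the ideals defining the $R_j$. It is an $R^\square_\loc$-algebra and inherits $\varphi$. The conclusion of Prop.~\ref{TW} passes to it by compactness.

Adjoin $h'$ variables to $R^\square_\loc$ to obtain a ring $R_*$ surjecting onto $A$. Adjoin these and $h$ more variables to $R_\infty$ and $\cR$, obtaining $R^+$ and $\cR^+$. Lem.~\ref{hensel} gives $R'\twoheadrightarrow R^+$ and $\widetilde\varphi:R'\to A$. Along $\Spec A[1/u]$, the ring $R'^?=R'\otimes_{R^\square_\loc}R_\loc^?$ has the same completed local rings as a power series ring over $R_\loc^?$. By \eqref{locdim}, that power series ring has dimension
\[d_1=\dim S_\infty+n^2|S|+h+h'.\]
We regard points of $A$ as points of $R'^1$. Since $\widetilde\varphi\equiv\varphi\bmod JA$, the point $x_i$ lies in $\Spec R^+$ and is given there by $r_i$ itself. Let $\widetilde\Sigma^?\subset\Spec R^+\subset\Spec R'$ be the preimage of $\Sigma^?$.

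\begin{pp}\label{key}
Let $\fq\in\Spec R'$ lie in the image of $\Spec A[1/u]$.
\begin{enumerate}
\item Each component of $\widetilde\Sigma^?$ through $\fq$ is a component of $\Spec R'^?$ of dimension $d_1$.
\item If $S_c=\varnothing$, then $\widetilde\Sigma^1$ and $\widetilde\Sigma^\chi$ contain the same generizations of $\fq$ of characteristic $p$.
\item $x_0\in\widetilde\Sigma^1$.
\item If $x_1\in\widetilde\Sigma^1$, then $\rho_1$ is automorphic.
\end{enumerate}
\end{pp}
\begin{proof}
We may assume $\fq\in\Spec R^+$. As $\fh$ nearly spans, the ideal generated by $\varphi(\fd)$ contains $u^{2n^2}$. Since $N-C>2n^2$, it follows that $\fq\notin V(\fd)$.

We claim that $V(\fJ^?\cR)\smallsetminus V(\fd)$ lies in $\Spec(R_\infty\otimes R^?_\loc)$, where we invert $p$ if $S_c\ne\varnothing$. (In that case $\fq$ has characteristic $0$.) Apart from the conditions at $S_c$, the ideal defining $R_j\otimes R_\loc^?$ has generators of two kinds. The first are relations among characteristic polynomials, which kill $M_j^?$. The second are the entries of matrices $\rho^{\mathrm{univ}}(x)$, where $x$ is an element of the group algebra acting as zero in every eigenform's Galois representation. All $\tr(gx)$ then kill $M_j^?$. By Cramer's rule, $\fd\cdot\rho^{\mathrm{univ}}(x)$ has entries in $\Ann(M_j^?)\cR$. These inclusions pass to the limit.

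At $v\in S_c$ it suffices to consider a point $y$ with values in $\cO$, after enlarging $\cO$. Let $d$ generate $y(\fd)\neq0$. For each $l$ and most $j$, $y\bmod\varpi^l$ factors through $R_j$, and its restriction to $P$ factors through the Hecke algebra $\mathbb T$ of finitely many eigenforms. The image of $\mathbb T[G_L]$ in the product of their matrix algebras is a crystalline $G_v$-lattice with weights in the fixed interval. By Cramer's rule, $x\mapsto d\rho_y(x)\bmod\varpi^l$ factors through this lattice. Its image contains $d^2M_n(\cO/\varpi^l)$. Letting $l$ grow and applying \cite{Liu} proves the claim.

By flatness, the components of $V(\fJ^?\cR^+)$ through $\fq$ dominate components of $V(\fJ^?)$ through its image. All of the latter occur, and dimensions increase by $d_1-\dim S_\infty$. By the claim, the former components lie in $\Spec R'^?$, whose components through $\fq$ have dimension at most $d_1$. This proves (1). It also verifies the hypothesis of Lem.~\ref{patch}(3) at the images of $\fq$ and its generizations. Now (2) follows from Lem.~\ref{patch}(1), and (3) from Lem.~\ref{patch}(2) and the automorphy of $\rho_0$.

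For (4), let $\fp\subset P$ be the prime of $\rho_1$. If $M_0^1\otimes k(\fp)\ne0$, then $\rho_1|_{G_L}$ comes from a classical eigenform. It is irreducible, so base change and soluble descent finish the proof. Suppose instead that some $f\in P\smallsetminus\fp$ kills $M^1_0$.

Modulo $p^j$, the Iwahori--Hecke algebra at $v\in Q_j$ is the group algebra of $\bZ^n\rtimes\mathfrak S_n$. The element $\sum_{w\in\mathfrak S_n}w$ maps into the forms of hyperspecial level. Let $X_1,\dots,X_n$ be the basis of $\bZ^n$, and write $\prod_{a\ne b}(X_a\otimes1-1\otimes X_b)=\sum_i\xi_i\otimes\xi'_i$. Then
\[\sum_i\xi_i\Big(\sum_ww\Big)\xi_i'=\prod_{a\ne b}(X_a-X_b),\]
and the right side acts as a unit times $\disc\Frob_v$. Put $\delta_j=\prod_{v\in Q_j}\disc\Frob_v\in P$. It follows that $f\delta_j$ kills $M_j^1/(\mathfrak a,p^j)$.

For some $e$ independent of $j$ we have $\mathfrak a^e\subset(Y_{i,a})$, and the $Y_{i,a}$ lie in $\fp$. So $(f\delta_j)^e$ kills $M^1_j/(\fp,p^j)$. Its value at $\fp$ has bounded valuation, since each $\disc\rho_1(\Frob_v)$ divides $x_1(u)$. Hence $M^1_j/\fp$ is killed by a fixed power of $\varpi$ for large $j$. Lem.~\ref{patch} gives $x_1\notin\widetilde\Sigma^1$, contrary to assumption.
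\end{proof}

\subsection{Proofs of the lifting theorems}
\begin{proof}[Proof of Thm.~\ref{minlift}]
Use the family of Prop.~\ref{family2}. The reduced scheme underlying each local factor of $R_\loc^1$ is regular at $x_0$. At $S_o$ this follows from Lem.~\ref{ord} and the condition on gaps, and at $S_c$ from \cite{Kis}. At $T$ it follows from the genericity of the automorphic local component \cite[Lem.~1.3.2]{BLGGT}. So only one component of $\Spec R'^1$ passes through $x_0$. It lies in $\widetilde\Sigma^1$, and it contains the image of the irreducible scheme $\Spec A$. Now apply Prop.~\ref{key}(4).
\end{proof}

\begin{proof}[Proof of Thm.~\ref{ordlift}]
Use the family of Prop.~\ref{family1}. The completion of $R'^1$ at $x_0$ is a power series ring over the completion of $R^1_\loc$ at $x_0$, so its minimal primes are extended from the latter. The local data are constant on $Z_0$, so these primes map to zero in the completed local ring of $Z_0$. Thus every component through $x_0$ contains the image of $Z_0$. Hence $z\in\widetilde\Sigma^1$, and so $z\in\widetilde\Sigma^\chi$.

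The point $z$ lies over the closed point of $R_\loc^\square$. Let $\widehat R$ be the completed local ring of $R'$ at $z$. It is also the completion at $z$ of a power series ring over $R_\loc^\square$. For each prime $\fr$ of $R^\square_\loc$, the ideal $\fr\widehat R$ is prime. Indeed, the normalization of $R^\square_\loc/\fr$ is local, and $k$ is algebraically closed in $k((t))$. So the power series ring over this normalization has just one prime above $z$, and excellence gives the assertion. The components of $\widehat R\otimes R^?_\loc$ and of its special fibre therefore correspond to those of $R_\loc^?$ and of its special fibre, compatibly with inclusions and codimensions.

Call a component \emph{large} if it has the maximal dimension. By Lem.~\ref{tame}, Lem.~\ref{ord} and \cite[Lem.~3.3]{BLGHT}:
\begin{itemize}
\item $R^\chi_\loc$ has one large component, and it contains every large component of the common special fibre.
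\item Each large component of $R_\loc^1$ contains a large component of the special fibre that lies on no other component.
\end{itemize}
Prop.~\ref{key}(1),(2) now show that
\begin{equation}\label{all}
V(\fr\widehat R)\text{ maps into }\widetilde\Sigma^1\text{ for every large component }V(\fr)\text{ of }\Spec R_\loc^1.
\end{equation}
Choose $\fr$ through the local data of $\rho_1$, as Lem.~\ref{ord} allows. It vanishes on $Z_1$, so the generic point of $Z_1$ maps into the closed set $\widetilde\Sigma^1$. Hence $x_1\in\widetilde\Sigma^1$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{types}]
In \eqref{all} choose $\fr$ lying over $X_{\mathbf n_v}$ for each $v\in T$. Let $\mathfrak P\supset\fJ^1$ be the image of $\fr\widehat R$ in $\Spec P$. We choose three functions not vanishing at $\mathfrak P$.

First, consider the locus in $\cX_U$ where, for some $v\in T$, the local pair lies on $X_{\mathbf n}$ with $\mathbf n\ne\mathbf n_v$. It is closed and stable under conjugation. By Lem.~\ref{smooth} it is the preimage of a closed subset of $U$, which misses the image of $\mathfrak P$. Choose $f'\in\cC\smallsetminus\mathfrak P$ vanishing on it.

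Second, by Prop.~\ref{family1}(3), some determinant $f''=\det(\tr g_a^{n!}g_b'^{\,n!})$ is non-zero at $z$. The argument is the one used for $\fd$ in Prop.~\ref{key}.

Third, put $f_j=\prod_{v\in Q_j}\prod_{a\ne b}(\alpha_{v,a}-q_v\alpha_{v,b})\in P$, where the $\alpha_{v,a}$ are the eigenvalues of $\Frob_v$. Its limit is, up to sign, a product of $q$ limits of discriminants. Each of these divides $u$ under $\varphi$, and so is non-zero at $z$.

Thus $\lim f'f''f_j\notin\fJ^1$, and $f'f''f_j$ acts non-trivially on $M_j^1$ for some $j$. Classical weights with gaps at least $K$ are Zariski dense in $\Spec\Lambda$. So some eigenform of such a weight has $f'f''f_j\ne0$. Its Galois representation is irreducible, has monodromy of type $\mathbf n_v$ at $T$, and has no monodromy at $Q_j$. If it were reducible on an open normal subgroup, the constituents would be distinct by regularity. Every $n!$-th power would preserve each of them, contradicting $f''\ne0$. The base change of this eigenform is the required $\pi$.
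\end{proof}

\section{Level-raising at an inert place}\label{LR}

\subsection{Statement of main result}
\begin{thm}\label{seed}
Let $F$ be standard, and let $v\nmid2p$ be a place of $F^+$ inert in $F$. Let $\overline\chi_1,\dots,\overline\chi_n:G_F\to\overline{\mathbb F}_p^\times$ be unramified characters with $\overline\chi_i\overline\chi_i^c=1$. Then there is a RACSDC representation $\pi$ of $\GL_n(\bA_F)$ such that:
\begin{enumerate}
\item $\overline r_{\pi,\iota}^{\mathrm{ss}}\cong\bigoplus\overline\chi_i$.
\item $r_{\pi,\iota}$ is ordinary above $p$, with all gaps at least $2$.
\item $\pi_v$ is the Steinberg representation. In particular, $r_{\pi,\iota}$ is strongly irreducible.
\end{enumerate}
\end{thm}

\subsection{The Weil representation}
Let $K'/K$ be the unramified quadratic extension $F_v/F_v^+$, and let $\ell$ be its residue characteristic. Let $\eta$ be the unramified quadratic character of $K'^\times$. Since $\zeta_{2p}\in F$, we have $p\mid q_v+1$. So the $p$-part $\Delta$ of the norm one group $U(1)$ is non-trivial.

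View a character $\theta$ of $\Delta$ as a character of $U(1)$, and put $\theta_{K'}(x)=\theta(x/x^c)$. Let $\mathsf G=G(K)$, with $n\ge2$. For $\theta\ne1$, the parameter
\[\phi_\theta=(\eta\otimes S_{n-1})\oplus\eta^{n-1}\theta_{K'}\]
is discrete, and its packet on $\mathsf G$ has two members. Here $S_m$ is the $m$-dimensional irreducible representation of the Deligne $\mathrm{SL}_2$.

Let $W^\pm$ be the two skew-hermitian lines. Form the Weil representation of $\mathsf G\times U(W^\pm)$ with the splitting characters $\eta$ and $\eta^n$. Let $\Theta_n^\pm(\theta)$ be its $\theta$-isotypic part. It is zero or irreducible and admissible \cite{MVW}. Let $n_0^\pm(\theta)$ be the least $m\equiv n\bmod2$ with $\Theta_m^\pm(\theta)\ne0$, and let $\widehat\Theta_n^\pm(\theta)$ be the Aubert dual of $\Theta_n^\pm(\theta)$.

\begin{lemma}\label{theta}
Let $\theta\ne1$.
\begin{enumerate}
\item For each sign, $n_0^\pm(\theta)$ and $n_0^\pm(1)$ are at most $3$, and differ by $2$.
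\item The representations $\widehat\Theta_n^\pm(\theta)$ are the two members of the packet of $\phi_\theta$.
\item If $n\ge3$, then $\widehat\Theta_n^\pm(1)$ is square-integrable. If $n=2$, then $\Theta_2^+(1)\oplus\Theta_2^-(1)$ is parabolically induced.
\end{enumerate}
\end{lemma}
\begin{proof}
In the mixed model attached to an isotropic line, vectors are functions on $W^\pm$ with values in the Weil representation of rank $n-2$. The centre of the unipotent radical acts on the value at $x$ by an additive character proportional to $\langle x,x\rangle$. As $W^\pm$ is anisotropic, the Jacquet module is given by evaluation at $0$. Thus, for any $\theta'$, the normalized Jacquet module of $\Theta_n^\pm(\theta')$ is
\[\eta|\cdot|_{K'}^{1-n/2}\otimes\Theta^\pm_{n-2}(\theta'),\]
and the first occurrence is supercuspidal. The additive characters that occur also show that the two signs give non-isomorphic representations.

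For $n$ even, $n_0^\pm(1)=0$ and $n_0^\pm(\theta)=2$. For $n$ odd every character occurs in rank $3$. Occurrence of $\theta'$ in rank $1$ is decided by the root number of $\eta\theta'_{K'}$ \cite{HKS}. Use an additive character trivial on $K$. The root number of $\theta'_{K'}$ is then $1$, by the theorem of Fr\"ohlich and Queyrut. So that of $\eta\theta'_{K'}$ is a fixed sign times $(-1)^{a}$, where $a$ is the conductor exponent. This exponent is $1$ for $\theta$ and $0$ for the trivial character, which proves (1).

By \cite[Thm.~1.7]{Aub}, the cuspidal Jacquet module of $\widehat\Theta_n^\pm(\theta')$ is irreducible, with exponents $n/2-1,n/2-2,\dots,n_0/2$. Casselman's criterion gives square-integrability unless $n=2$ and $n_0=0$. In that case both $\Theta_2^\pm(1)$ embed in the unitary principal series of $\eta$, which has length at most two. This proves (3).

The supercuspidal representation $\Theta^\pm_{n_0}(\theta)$ has parameter $(\eta\otimes S_{n_0-1})\oplus\eta^{n_0-1}\theta_{K'}$ \cite[\S4]{AG}. Hence $\widehat\Theta_n^\pm(\theta)$ has the extended cuspidal support of $\phi_\theta$. A discrete parameter is determined by its extended cuspidal support, so (2) follows.
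\end{proof}

\begin{lemma}\label{congruence}
For each sign, $\Theta_n^\pm(\theta)$ and $\Theta_n^\pm(1)$ have stable $p$-adic lattices whose reductions agree up to finitely many trivial constituents.
\end{lemma}
\begin{proof}
Use the mixed model for a maximal isotropic subspace, of dimension $m\ge1$. It consists of Schwartz functions on $K'^m$ with values in the Weil representation of rank $n-2m\le1$, which we realize in a Schr\"odinger model. The operators involve only roots of unity and $q_v^{\pm1/2}$. So they preserve the functions with values in a suitable discrete valuation ring $\cO_1\subset\Qp$.

Let $\Omega$ be the invariants in this lattice of the prime-to-$p$ part of $U(1)$. Evaluation at $0$ gives an exact sequence
\[0\to\Omega'\to\Omega\to\Omega_0\to0,\]
equivariant for $\Delta\times\GL_m(\cO_{K'})$. The module $\Omega_0$ has finite rank, and $\GL_m(\cO_{K'})$ acts trivially on it. The module $\Omega'$ is flat over $\cO_1[\Delta]$, since $\Delta$ acts freely on $K'^m\smallsetminus0$.

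For a character $\theta'$ of $\Delta$, put $\Omega_{\theta'}=\Omega\otimes_{\cO_1[\Delta],\theta'}\cO_1$. The corresponding module for $\Omega'$ is torsion-free and injects into $\Omega_{\theta'}$. So the torsion of $\Omega_{\theta'}$ embeds in $\Omega_0\otimes_{\theta'}\cO_1$, and has finite length. The group $\mathsf G$ is isotropic, so it acts on this torsion through $\det$. The subgroup $\GL_m(\cO_{K'})$ acts trivially and has surjective determinant in $U(1)$, so $\mathsf G$ acts trivially.

The torsion-free quotient of $\Omega_{\theta'}$ is a lattice in $\Theta_n^\pm(\theta')$. The reduction of $\Omega_{\theta'}$ is independent of $\theta'$, since $\Delta$ is a $p$-group. The lemma follows.
\end{proof}

\begin{pp}\label{raise}
Let $\cA$ be an admissible representation of $\mathsf G$ over $\Qp$ that is a direct sum of irreducible tempered representations. Suppose that, whenever $V$ is an open normal pro-$\ell$ subgroup of a compact open subgroup $V'$, the space $\cA^V$ has a lattice that is projective over the group ring of $V'/V$. If $\cA$ contains a member of the packet of $\phi_\theta$, with $\theta\neq1$, then it contains the Steinberg representation $\St$.
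\end{pp}
\begin{proof}
For $\sigma$ of finite length put $\EP(\sigma)=\sum_i(-1)^i\dim\operatorname{Ext}^i_{\mathsf G}(\sigma,\cA)$. The resolution of Schneider and Stuhler \cite{SS} gives
\[\EP(\sigma)=\sum_x(-1)^{\dim x}\dim\Hom_{\mathsf G_x}(\sigma^{V_x},\cA^{V_x}).\]
Here $x$ runs over the facets of a chamber, $\mathsf G_x$ is the parahoric subgroup, and $V_x$ is a sufficiently deep congruence subgroup. By projectivity, each term depends only on the Brauer character of $\sigma^{V_x}$.

The functional $\EP$ vanishes on properly induced representations \cite{SS}. Hence $\EP(\sigma)=(-1)^a\EP(\widehat\sigma)$ for irreducible $\sigma$, where $a$ is the number of general linear factors in its cuspidal support. If $\sigma$ is square-integrable, then it has no higher extensions with tempered representations \cite{Mey}, so $\EP(\sigma)$ is its multiplicity in $\cA$.

Suppose that $\St$ does not occur. Then $\EP(1)=0$, and Lem.~\ref{congruence} gives
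\[\EP(\Theta_n^\pm(\theta))=\EP(\Theta_n^\pm(1)).\]
If $n\ge3$, the two sides are the multiplicities of $\widehat\Theta_n^\pm(\theta)$ and $\widehat\Theta_n^\pm(1)$, each multiplied by its sign $(-1)^{(n-n_0)/2}$. The two signs are opposite by Lem.~\ref{theta}(1), so both multiplicities vanish. If $n=2$, add the equations for $W^+$ and $W^-$. The right side is zero by Lem.~\ref{theta}(3), and the left side is minus the total multiplicity of the packet. In both cases the packet does not occur, a contradiction.
\end{proof}

\subsection{Proof of Thm.~\ref{seed}}
\begin{lemma}\label{chars}
Let $F$ be standard, and let $w$ and $h_\tau$ be integers with $h_\tau+h_{\tau c}=w$ for all $\tau:F\to\Qp$. There is a residually trivial algebraic character $b$ of $G_F$ with weights $h_\tau$ and $bb^c=\epsilon^{-w}$. Given $v$ and $\theta$ as above, possibly with $\theta=1$, we may require that $b$ be given by $\theta_{K'}$ on inertia at $v$.
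\end{lemma}
\begin{proof}
Let $V\subset\widehat\cO_F^\times$ be open, stable under $c$, maximal at $v$, and containing no non-trivial root of unity of $F$. Prescribe the unitary Hecke character to be $\delta_{F/F^+}^w$ on $\bA_{F^+}^\times$, of the required type on $F_\infty^\times$, and $\theta_{K'}$ on $V$. If $x\in F^\times$ lies in the product of these groups, then $x/x^c$ is a root of unity in $V$, so $x\in F^+$. The prescriptions are therefore consistent, and extend to a Hecke character. Divide the associated Galois character by the Teichm\"uller lift of its reduction. This preserves the other properties, because $\overline\epsilon|_{G_F}=1$ and $\theta$ has $p$-power order.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{seed}]
We use the following consequences of \cite{Mok,KMSW}, for weights with all gaps at least $2$. Such weights exclude a non-trivial Arthur $\mathrm{SL}_2$.
\begin{itemize}
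\item Each automorphic representation of $G$ belongs to the packet of an isobaric sum of conjugate self-dual cuspidal representations. These are tempered \cite{Car}, so its component at $v$ is tempered.
\item A member of such a packet is automorphic exactly when the product of its local characters is trivial on the global component group.
\end{itemize}

For $n=1$ take the Teichm\"uller lift of $\overline\chi_1$. Suppose that $\pi'$ has been constructed for $\overline\chi_1,\dots,\overline\chi_{n-1}$, and fix $\theta\ne1$. Using Lem.~\ref{chars} and a Teichm\"uller lift, choose characters $a,b$ with
\[aa^c=\epsilon^{-1},\quad\overline a=1,\qquad bb^c=\epsilon^{1-n},\quad\overline b=\overline\chi_n.\]
Take $a$ unramified at $v$, and $b$ of type $\theta_{K'}$ there. At one place in each conjugate pair above $p$, take the weights of $b$ much larger than those of $r_{\pi',\iota}\otimes a$.

Then $(r_{\pi',\iota}\otimes a)\oplus b$ is ordinary with gaps at least $2$. It corresponds to an $\iota$-ordinary isobaric sum of two cuspidal representations, whose parameter at $v$ is $\phi_\theta$. The global component group maps isomorphically to the local one at $v$. So, whatever members we choose elsewhere, one member at $v$ makes the product automorphic.

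Fix a sufficiently small level away from $v$ at which this representation has an ordinary vector. Let $\cA$ be the space of ordinary forms of this weight and level, with arbitrary level at $v$, localized at $\bigoplus\overline\chi_i$. Compact open subgroups of $\mathsf G$ act freely on the underlying double coset space, and localization and the ordinary projector cut out integral direct summands. So Prop.~\ref{raise} applies, and some representation contributing to $\cA$ is Steinberg at $v$. Its parameter is irreducible at $v$, so it is a single cuspidal representation $\pi$.

Finally, $r_{\pi,\iota}$ is semisimple and has a regular monodromy operator at $v$. It is therefore irreducible on every open subgroup.
\end{proof}

\section{Deduction of Thm.~\ref{main}}\label{deduction}

\subsection{Preliminaries}
\begin{lemma}\label{reduce}
It suffices to prove Thm.~\ref{main} when $n\ge2$, $F$ is standard, $\mu|_{G_F}=\epsilon^{1-n}$, and the residual characters are unramified with $\overline\chi_i\overline\chi_i^c=1$.
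\end{lemma}
\begin{proof}
The case $n=1$ is class field theory. A soluble extension makes $F$ standard. The algebraic character $\mu$ is a power of $\epsilon$ times a character of finite order. The latter is totally even after multiplication by a power of $\delta_{F/F^+}$, so a totally real extension kills it. Now twist by a character from Lem.~\ref{chars}.

The character $\overline\chi_i\overline\chi_i^c$ extends to $G_{F^+}$ as the composite of $\overline\chi_i$ with the transfer. This extension is totally even, so it too can be killed. A last extension removes the ramification of the $\overline\chi_i$.
\end{proof}

\begin{lemma}\label{lattice}
Let $\rho$ be polarized and as in Lem.~\ref{reduce}. After enlarging $E$, it comes from a polarized homomorphism to $\cG_n(\cO)$ whose reduction depends only on $\overline\rho^{\mathrm{ss}}$.
\end{lemma}
\begin{proof}
Rescale a basis that triangularizes the reduction. Over a ramified extension, this gives a stable lattice $\mathcal L$ on whose reduction $\bigcap\ker\overline\chi_i$ acts trivially. The dual lattice $\mathcal L^*$ has the same property. After adjoining $\varpi^{1/2}$, so does
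\[\sum_{a\in\bZ}\varpi^{a/2}\mathcal L\cap\varpi^{-a/2}\mathcal L^*.\]
A basis adapted to both $\mathcal L$ and $\mathcal L^*$ shows that this lattice is self-dual.

Its reduction is the orthogonal sum of its isotypic parts. After enlarging $k$, each part is an orthogonal sum of at most one line $\langle1\rangle$ and of planes with bases $e,f$ satisfying $\langle e,e\rangle=0$ and $\langle e,f\rangle=1$. Lift these bases, and replace each pair by $\varpi^{-1/3}e,\varpi^{1/3}f$, where $\varpi$ is the current uniformizer. The reduced representation stays diagonal, and now also $\langle f,f\rangle=0$ in the reduction. This normal form depends only on the characters and their multiplicities.
\end{proof}

\subsection{Proof of the main result}
Make the reductions of Lem.~\ref{reduce}. Thm.~\ref{seed} gives an ordinary, strongly irreducible, automorphic lift of $\overline\rho^{\mathrm{ss}}$. If $\rho$ is ordinary at all $p$-adic places, then Lem.~\ref{lattice} and Thm.~\ref{ordlift} finish the proof.

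Otherwise we follow the pattern of \cite[Prop.~4.1.1]{BLGGT}. Apply Thm.~\ref{types} and enlarge $F$. We get an ordinary, strongly irreducible, automorphic $\rho'$ with the same monodromy types as $\rho$ away from $p$. We take its gaps much larger than all differences of weights of $\rho$. Then $\rho'$ is potentially crystalline, hence potentially diagonalizable \cite[Lem.~1.4.3]{BLGGT}. By Lem.~\ref{lattice}, $\rho$ and $\rho'$ come from polarized homomorphisms with the same reduction.

Let $H'\subset G_{F(\zeta_{p^\infty})}$ be an open subgroup on which $\rho$ and $\rho'$ have connected Zariski closure. Choose a cyclic CM extension $M/F$ of degree $n$, split above $p$, such that $H'$ surjects onto $\Gal(M/F)=\langle s\rangle$. Choose one place $v$ from each conjugate pair above $p$, and label the places above it $w_a=s^aw_0$, for $0\le a<n$.

Lem.~\ref{chars} gives residually trivial characters $b,b'$ of $G_M$ with $bb^c=b'b'^c=\epsilon^{n-n^2}$ and the following weights.
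\begin{itemize}
\item If $\rho$ is ordinary at $v$, both have parallel weight $aK$ at $w_a$, with $K$ very large.
\item Otherwise, $\rho$ and $\rho'$ connect over a finite extension to sums $\bigoplus\psi_a$ and $\bigoplus\psi_a'$. We enlarge $F$, before choosing $H'$ and $M$, so that this holds over $F_v$. At $w_a$ give $b$ the weights of $\psi'_a$, and $b'$ the weights of $\psi_a$.
\end{itemize}
At one place of the second kind, order both sums so that their weights at one fixed embedding increase with $a$. Put
\[\rho_1=\rho\otimes\Ind_{G_M}^{G_F}b,\qquad\rho_0=\rho'\otimes\Ind_{G_M}^{G_F}b'.\]
These are regular of rank $n^2$. With the induced lattices and pairings, they come from polarized homomorphisms with the same soluble reduction. We check the conditions of Thm.~\ref{minlift}.

Condition (2) holds by the choice of $\rho'$. For (3), at places of the first kind both representations are ordinary and $\rho_0$ has gaps at least $2$. At places of the second kind, over a finite extension, both connect to $\bigoplus_{a,a'}\psi_a\psi'_{a'}$. Here we use that crystalline characters with the same weights and reduction connect, and that connecting is transitive and compatible with sums and tensor products \cite[\S1.4]{BLGGT}.

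For (1), take a subgroup of $\langle s\rangle$ and form the products of the conjugates of $b$ over its cosets. By our ordering, distinct cosets give products with distinct weights. The ratio of two such products is conjugate self-dual of infinite order, so it has infinite order on $H'\cap G_M$.

For the trivial subgroup, this shows that the conjugates of $\rho\otimes b$ are non-isomorphic on $H'\cap G_M$. Hence $\rho_1|_{H'}$ is irreducible. For general subgroups it shows that, on each component of the Zariski closure of $(\Ind b)(H')$, the cycle products of a generic monomial matrix are distinct. Such a matrix has distinct eigenvalues.

The image of $\Ind b$ is soluble. So the Zariski closure of $(\rho,\Ind b)(H')$ contains $\mathbf G^{\mathrm{der}}\times1$, where $\mathbf G$ is the closure of $\rho(H')$. The weights of $\mathbf G^{\mathrm{der}}$ are distinct. Multiplying by a generic element of $\mathbf G^{\mathrm{der}}$ shows that $\disc\rho_1$ vanishes identically on no component. Its non-vanishing set is therefore open and dense in $H'$. The same arguments apply to $\rho_0$, which proves (1).

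The representation $\rho_0$ is automorphic by cyclic base change and automorphic induction, and is cuspidal because it is irreducible. By Thm.~\ref{minlift}, $\rho_1=\Ind(\rho|_{G_M}\otimes b)$ is automorphic. Then $\rho|_{G_M}\otimes b$ is automorphic \cite[Lem.~2.2.4]{BLGGT}. Untwisting and soluble descent show that $\rho$ is automorphic. \qed

\end{document}
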